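\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[a4paper]{geometry}

\newcommand{\ep}{\varepsilon}
\newcommand{\re}{\mathbb{R}}
\newcommand{\LS}{\mathcal{LS}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\step}[1]{\paragraph{\textmd{\textit{#1}}}}
\renewcommand{\labelenumi}{(\arabic{enumi})}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thmbibl}{Theorem}
\renewcommand{\thethmbibl}{\Alph{thmbibl}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\title{Blow-up and optimal life span for the classical Kirchhoff equation}
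\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the classical Kirchhoff equation, with affine nonlinearity and no external force, has smooth solutions that blow up in finite time. This holds for the vibrating string, and for the Laplacian on any open set or torus. The data can be taken in any class that is not quasi-analytic, and in the whole space they can be taken arbitrarily small in that class.

We also determine, up to multiplicative constants, the shortest life span of data within distance $\ep$ of a large ball in an arbitrary generalized Gevrey class. In particular, the almost global existence estimates of M.~Ghisi and M.~Gobbino are optimal as uniform bounds.

\medskip
\noindent{\bf Mathematics Subject Classification 2020 (MSC2020):} 35L90, 35L72, 35B44, 37J40.
\end{abstract}

\section{Introduction}

Given a nonnegative self-adjoint operator $A$ on a real Hilbert space $H$, we study the Cauchy problem
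\begin{equation}
u''(t)+m\left(|A^{1/2}u(t)|^{2}\right)Au(t)=0,
\qquad u(0)=u_{0},\quad u'(0)=u_{1}.
\label{K}
\end{equation}
Kirchhoff's model for the elastic string corresponds to $m(\sigma)=1+\sigma$ and $A=-\partial_{x}^{2}$ on an interval.

\step{Local and global existence}
Problem (\ref{K}) is locally well posed in $D(A^{3/4})\times D(A^{1/4})$, see \cite{Bernstein,AP}. The solution is global for analytic data \cite{Bernstein} and for quasi-analytic data \cite{Nishihara,GG-qa}. It is also global for small data with enough decay in dispersive settings \cite{GH,DS}, and for Pohozaev's special nonlinearity \cite{Pohozaev,CKV}. Whether all smooth data give global solutions has been the central question in the subject since Bernstein's paper. A positive answer for Gevrey data was announced in the preprint \cite{MR}, but later works such as \cite{BGGH} list the problem as open.

\step{Life span estimates}
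For small data, lower bounds for the life span were obtained in \cite{BH1,BH2,Martinez,LX}. Ghisi and Gobbino \cite{GG-age} considered instead perturbations of size $\ep$ of a large datum with a global solution. They proved lower bounds of order
\begin{equation}
|\log\ep|,\qquad \log|\log\ep|,\qquad \log\log|\log\ep|
\label{rates}
\end{equation}
when the datum is, respectively, finite dimensional, analytic, or in the classical quasi-analytic class. They left open whether these rates can be improved.

\step{Blow-up with an external force}
In \cite{GG-road} the same authors showed that a heteroclinic connection between two simple modes leads to blow-up for (\ref{K}) with a regular forcing term. In the recent preprint \cite{GG-bill} they construct such a connection for a specially designed $m$, which has two sharp peaks. To our knowledge, no blow-up example was known without a force, for any $m$.

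\step{Our contribution}
We obtain two results.
\begin{itemize}
\item In Theorem~\ref{thm:blowup} we prove blow-up for (\ref{K}) itself, with $m(\sigma)=1+\sigma$, for data in any class that is not quasi-analytic. Thus the global existence question has a negative answer, and the quasi-analytic threshold of \cite{Nishihara,GG-qa} is exact.
\item In Theorem~\ref{thm:span} we extend (\ref{rates}) to every weight by a single formula, and we prove a matching upper bound.
\end{itemize}

\step{Overview of the technique}
As in \cite{GG-road}, energy moves to high frequencies along a chain of heteroclinic orbits. For $m(\sigma)=1+\sigma$, a simple mode is unstable with respect to slightly higher frequencies \cite{CW}, but linearly stable with respect to lower ones. Hence a direct connection of the type used in \cite{GG-road} is not available, and we use a third mode as a catalyst.

First we show that a system of two modes has a horseshoe. At small energy the splitting of separatrices is too small to be computed directly. We therefore continue it analytically to a buckled string, whose tension at rest is negative, and compute it near the unstable equilibrium. As in \cite{GG-bill}, a nearly isotropic scaling produces an explicit limit map.

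Then we add a mode whose frequency is very close to the first one. The two nearby modes exchange energy like a pendulum whose stiffness depends on the itinerary in the horseshoe, and a suitable itinerary transfers all the energy to the higher one. Steering slow variables by switching between periodic orbits of a horseshoe is an idea from \cite{GT,BG}.

Finally we join infinitely many transfers by a degree argument. Since no force is available to switch modes on and off, we must show that each mode stays small before and after its use.

\step{Structure of the paper}
Section~\ref{sec:statements} contains the setting and the main results. The heteroclinic chain is built in section~\ref{sec:chain}, and a solution that follows it in section~\ref{sec:cascade}. The main results are deduced in section~\ref{sec:proofs}.

\section{Statements}\label{sec:statements}

We always assume the following.
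\begin{list}{}{\setlength{\leftmargin}{4em}\setlength{\labelwidth}{4em}}
\item[(Hp-$A$)] $A$ is a nonnegative self-adjoint operator on a real Hilbert space $H$.
\item[(Hp-$m$)] $m:[0,+\infty)\to\re$ is of class $C^{1}$ and $m\geq\nu_{0}>0$.
\end{list}
In the blow-up results we also assume the following.
\begin{list}{}{\setlength{\leftmargin}{4em}\setlength{\labelwidth}{4em}}
\item[(Hp-K)] $m(\sigma)=1+\sigma$.
\item[(Hp-S)] For every $\delta>0$, the spectrum of $A^{1/2}$ meets $[\lambda,(1+\delta)\lambda]$ for all large $\lambda$.
\end{list}
Any $m(\sigma)=a+b\sigma$ with $a,b>0$ reduces to (Hp-K) by scaling. Condition (Hp-S) holds for $-\Delta$ on a flat torus, and on any open subset of $\re^{d}$ with Dirichlet or Neumann conditions. Indeed, the functions $f_{\lambda}=f(x)\cos(\lambda x_{1})$, with a fixed cut-off $f$, satisfy $|(A-\lambda^{2})f_{\lambda}|\leq C\lambda|f_{\lambda}|$ for large $\lambda$.

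We set $M(\sigma):=\int_{0}^{\sigma}m$, and we call \emph{datum} any pair in $D(A^{3/4})\times D(A^{1/4})$. The local theory is as follows (see \cite{AP}).

\begin{thmbibl}[Local existence]\label{thm:local}
For every datum, problem (\ref{K}) has a unique maximal solution in $C^{0}([0,T),D(A^{3/4}))\cap C^{1}([0,T),D(A^{1/4}))$. Its energy $|u'|^{2}+M(|A^{1/2}u|^{2})$ is constant. If $T<+\infty$, then $|A^{1/4}u'|+|A^{3/4}u|$ is unbounded on $[0,T)$.
\end{thmbibl}

The number $T$ is the \emph{life span}, denoted by $\LS(u_{0},u_{1})$.

\begin{defn}[Weights]
A \emph{weight} is an increasing homeomorphism $\varphi$ of $[0,+\infty)$. Given a datum, let $\varpi$ be the sum of the spectral measures of $A^{1/2}u_{0}$ and $u_{1}$ with respect to $A^{1/2}$. We set
$$\|(u_{0},u_{1})\|_{\varphi}^{2}:=\int(1+\lambda)e^{\varphi(\lambda)}\,d\varpi(\lambda),
\qquad
\|(u_{0},u_{1})\|_{0}^{2}:=\int(1+\lambda)\,d\varpi(\lambda).$$
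\end{defn}

The quantity $\|\cdot\|_{0}$ is the one used in \cite{GG-age} to measure perturbations. Our first result is the following.

\begin{thm}[Finite time blow-up]\label{thm:blowup}
Assume (Hp-K) and (Hp-S), and let $\varphi$ be a weight such that
\begin{equation}
\int_{1}^{+\infty}\frac{\varphi(\sigma)}{\sigma^{2}}\,d\sigma<+\infty.
\label{nqa}
\end{equation}
Then for every $\ep>0$ the following hold.
\begin{enumerate}
\item \emph{(Small energy).} There exists a datum with
$$\|(u_{0},u_{1})\|_{\varphi}<+\infty,\qquad |u_{1}|^{2}+|A^{1/2}u_{0}|^{2}\leq\ep,\qquad \LS(u_{0},u_{1})\leq\ep.$$
\item \emph{(Small data).} If the spectrum of $A$ contains a half-line, as for $-\Delta$ on $\re^{d}$, then there exists a datum with $|u_{0}|+\|(u_{0},u_{1})\|_{\varphi}\leq\ep$ and finite life span.
\end{enumerate}
\end{thm}

If $\varphi(\sigma)=\sigma/\log^{2}\sigma$ for large $\sigma$, these data belong to all Gevrey classes of order $s>1$. If (\ref{nqa}) fails, all data with finite $\|\cdot\|_{\varphi}$ give global solutions \cite{GG-qa}.

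For the second result we introduce the shortest life span near a ball,
$$\LS_{\varphi,R}(\ep):=\inf\left\{\LS(u_{0}+v_{0},u_{1}+v_{1}):\|(u_{0},u_{1})\|_{\varphi}\leq R,\ \|(v_{0},v_{1})\|_{0}\leq\ep\right\},$$
and the function
$$\cT_{\varphi}(\ep):=\int_{1}^{+\infty}\frac{\min\{\varphi(\sigma),|\log\ep|\}}{\sigma^{2}}\,d\sigma.$$

\begin{thm}[Optimal almost global existence]\label{thm:span}
Let $\varphi$ be any weight. The following estimates hold for all $\ep\in(0,1/2)$, with a constant $C$ independent of $\ep$.
\begin{enumerate}
\item \emph{(Lower bound).} For every $R>0$ we have $\LS_{\varphi,R}(\ep)\geq\cT_{\varphi}(\ep)/C$.
\item \emph{(Upper bound).} Under (Hp-K) and (Hp-S), for every large enough $R$ we have $\LS_{\varphi,R}(\ep)\leq C\,\cT_{\varphi}(\ep)$.
\item \emph{(Simple modes).} Under (Hp-K) and (Hp-S), every large enough eigenvalue of $A$ has an eigenvector $u_{0}$, independent of $\ep$, such that
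$$\inf\left\{\LS(u_{0}+v_{0},v_{1}):\|(v_{0},v_{1})\|_{0}\leq\ep\right\}\leq C|\log\ep|.$$
\end{enumerate}
\end{thm}

Statement (3) matches the first rate in (\ref{rates}). The other two rates are the orders of $\cT_{\varphi}$ for $\varphi(\sigma)=r_{0}\sigma$ and $\varphi(\sigma)=\sigma/\log(2+\sigma)$.

\begin{rmk}[What is not proved]
In statement (2) of Theorem~\ref{thm:span} the point of the ball may depend on $\ep$, so it is the uniform estimate that is optimal. On bounded domains our blow-up data have small energy, but they are not small in $D(A^{3/4})\times D(A^{1/4})$. We do not treat other nonlinearities.
\end{rmk}

\section{The heteroclinic chain}\label{sec:chain}

In this section and the next one we assume (Hp-K). Suppose that $A^{1/2}u=\sum x_{k}e_{k}$ and $u'=\sum p_{k}e_{k}$, where the $e_{k}$ are orthonormal and $Ae_{k}=\lambda_{k}^{2}e_{k}$. Then the \emph{modes} $z_{k}=(x_{k},p_{k})$ solve
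\begin{equation}
z_{k}'=\lambda_{k}\sA(c)z_{k},\qquad \sA(c)(x,p):=(p,-cx),\qquad c=1+\sum x_{k}^{2}.
\label{sys}
\end{equation}
We work on the energy level $\sum p_{k}^{2}+M(\sum x_{k}^{2})=H_{0}$. A \emph{simple mode} is the periodic orbit on which only one mode is nonzero, and $P$ denotes the simple mode with frequency~1.

A \emph{test mode} of frequency $r$ along an orbit is a solution of $\zeta'=r\sA(c(t))\zeta$. This is the linearized equation for a mode that vanishes on the orbit. Along a periodic orbit, we call $r$ elliptic or hyperbolic if the monodromy matrix has $|\mathrm{tr}|<2$ or $|\mathrm{tr}|>2$, respectively.

Given a finite set $S$ of modes, we write ``$O\to O'$ in $S$'' when $O$ and $O'$ are hyperbolic periodic orbits of the system with modes $S$, and the unstable manifold of $O$ meets the stable manifold of $O'$ transversally along some orbit. Hyperbolicity and transversality are meant within the energy level. We use the following standard facts (see \cite{KH,Palmer} for the first two, and \cite[\S\S6--7]{HPS} for the third).

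\begin{thmbibl}[Hyperbolic dynamics]\label{thm:hyp}
\mbox{}
\begin{enumerate}
\item The relation $\to$ in $S$ is transitive, and persists under small changes of the frequencies. Along a transverse connection the linearized return maps have an exponential dichotomy, whose projections converge at the two ends to those of $O$ and $O'$. Dichotomies persist under small perturbations, with a small change of rates.
\item A cycle of transverse connections is contained in a horseshoe. Every itinerary along the cycle, with long enough stays near the periodic orbits, is followed by an orbit of the horseshoe, with errors exponentially small in the length of the stays. Periodic itineraries give periodic orbits, and $O\to O'$ for any two periodic orbits of the horseshoe.
\item Let $\Lambda$ be a compact hyperbolic set of a diffeomorphism $f$, and let $F$ be $C^{1}$-close to $f\times\mathrm{id}$ near $\Lambda\times\mathbb{T}^{2}$. Then there is a normally hyperbolic family of tori $\mathbb{T}_{Z}$, $Z\in\Lambda$, with $F(\mathbb{T}_{Z})=\mathbb{T}_{f(Z)}$. They are $C^{1}$-close to $\{Z\}\times\mathbb{T}^{2}$ and depend continuously on $Z$ in $C^{1}$.
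\end{enumerate}
\end{thmbibl}

\subsection{Test modes}

\begin{lemma}[Adding a mode]\label{lem:add}
Let $O\to O'$ in $S$. With at most countably many exceptions, every frequency $r$ that is hyperbolic along both $O$ and $O'$ can be added to $S$ without losing the transversality of the connection.
\end{lemma}

\begin{proof}
The new mode decouples in the linearized system. Hence transversality fails only if $v''+r^{2}c(t)v=0$ has a nonzero solution that decays exponentially at both ends. Such solutions with different $r>0$ are orthogonal in the separable space $L^{2}(\re,c\,dt)$.
\end{proof}

Let $\kappa(r)$ be the logarithm of the spectral radius of the monodromy along $P$. It is a continuous function of $r$.

\begin{lemma}[The first instability interval dominates]\label{lem:hill}
Let $H_{0}$ be small. Along $P$, all $r\in(0,1)$ are elliptic, with a rotation angle that is continuous and strictly monotone in $r$. There is $r_{+}>1$ such that all $r\in(1,r_{+})$ are hyperbolic. Moreover $\kappa(r)\leq C/r$ and
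\begin{equation}
\int_{1}^{r_{+}}\kappa(r)\frac{dr}{r}>\int_{r_{+}}^{+\infty}\kappa(r)\frac{dr}{r}.
\label{dominate}
\end{equation}
\end{lemma}

\begin{proof}
For a test mode $(x,p)$, the variable $Y=c^{1/4}x+ic^{-1/4}p$ solves
\begin{equation}
Y'=-ir\sqrt{c}\,Y+\frac{c'}{4c}\overline{Y}.
\label{liouville}
\end{equation}
Take as new time $s$ the multiple of $\int\sqrt{c}\,dt$ for which $c$ has period $\pi$. Up to $O(H_{0}^{2})$, the orbit $P$ has angular frequency $1+\frac38H_{0}$ and $\sqrt c$ has mean $1+\frac14H_{0}$. Thus $dY/ds=-i\tilde{r}Y+q(s)\overline{Y}$, with
$$\tilde{r}=r\left(1-\tfrac18H_{0}+O(H_{0}^{2})\right),\qquad q=-\tfrac14H_{0}\sin 2s+O(H_{0}^{2})\quad\text{in }C^{1}.$$
The monodromy over $[0,\pi]$ is $Y\mapsto\mathsf{a}Y+\mathsf{b}\overline{Y}$, with $|\mathsf{a}|^{2}-|\mathsf{b}|^{2}=1$. Picard iteration gives, uniformly in $r$,
$$\mathsf{a}=e^{-i\pi\tilde{r}}+O(H_{0}^{2}),\qquad |\mathsf{b}|=\left|\int_{0}^{\pi}q(s)e^{2i\tilde{r}s}\,ds\right|+O(H_{0}^{3}),$$
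and an integration by parts gives $|\mathsf{b}|\leq CH_{0}/r$.

Now $\sinh^{2}(\kappa/2)$ is the positive part of $|\mathsf{b}|^{2}-(\mathrm{Im}\,\mathsf{a})^{2}$. So $\kappa$ vanishes unless $\tilde{r}$ is within $CH_{0}$ of an integer $l$. For $l=1$ this expression equals $\pi^{2}(H_{0}^{2}/64-(\tilde{r}-1)^{2})+O(H_{0}^{3})$.

The orbit $P$ is itself an antiperiodic test mode with one zero per period of $c$. Hence $r=1$ is an endpoint of the first instability interval of this Hill equation, and our expansions show that it is the left one. This gives the claims on $(0,1)$ and $(1,r_{+})$ (see \cite{MW}), and shows that the first integral in (\ref{dominate}) is at least $H_{0}^{2}/C$.

Near $l\geq2$ we have $\kappa\leq C\min\{H_{0}^{2},H_{0}/l\}$. Thus the second integral is $O(H_{0}^{3}|\log H_{0}|)$.
\end{proof}

Next we consider frequencies close to that of a nonzero mode $z=(x,p)$, which we take equal to~1. Set
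$$a:=p^{2}+cx^{2},\qquad g:=(1-c)\frac{x^{2}-p^{2}}{|z|^{4}}.$$
Let $\zeta_{r}$ be test modes of frequency $r$ with $\zeta_{1}=z$, and let $\zeta$ be a test mode of frequency 1 with Wronskian $z\wedge\zeta=1$. Differentiation gives
\begin{equation}
\left(z\wedge\partial_{r}\zeta_{r}|_{r=1}\right)'=-a,\qquad \left(\frac{z\cdot\zeta}{|z|^{2}}\right)'=g.
\label{meaning}
\end{equation}

If two modes have frequencies $1$ and $1+\eta$, we write them as
$$z_{1}=z\cos\theta-\ell\frac{z^{\perp}}{|z|^{2}}\sin\theta,\qquad
z_{2}=z\sin\theta+\ell\frac{z^{\perp}}{|z|^{2}}\cos\theta,\qquad z^{\perp}:=(-p,x).$$
Then $\ell=z_{1}\wedge z_{2}$, and $(z,\theta,\ell)$ are local coordinates near $\{\ell=0,\ z\neq0\}$. We have $x_{1}^{2}+x_{2}^{2}=x^{2}+O(\ell^{2})$, and the same for $p$. Since $\ell'=-\eta(p_{1}p_{2}+cx_{1}x_{2})$, system (\ref{sys}) becomes
\begin{equation}
\begin{gathered}
z'=\sA(c)z+O(\eta+\ell^{2}),\\
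\theta'=g\ell+O(\eta+\ell^{2}),\qquad \ell'=-\eta a\sin\theta\cos\theta+O(\eta\ell),
\end{gathered}
\label{slow}
\end{equation}
with analytic remainders. Formulae (\ref{meaning}) and (\ref{slow}) remain true if $c=c_{0}+\sum x_{k}^{2}$ with any real $c_{0}$.

\subsection{A nondegenerate homoclinic orbit}

Consider two modes with frequencies 1 and $\mu$, and let $a$ and $g$ refer to the first one. Let $\bar{a}$ and $\bar{g}$ be their integrals over half a period of $P$. If $\Gamma$ is homoclinic to $P$, let $a_{n}$ and $g_{n}$ be their integrals along $\Gamma$ between consecutive maxima of $c$, and set
$$\cN(\Gamma):=\sum_{n\in\mathbb{Z}}\left(\frac{a_{n}}{\bar{a}}-\frac{g_{n}}{\bar{g}}\right).$$

\begin{prop}[Transverse homoclinic orbit]\label{prop:homoclinic}
We have $\bar{g}<0<\bar{a}$. Moreover, arbitrarily close to any point $(H_{0}^{*},1)$ with $H_{0}^{*}>0$, there are pairs $(H_{0},\mu)$ with $\mu>1$ for which $P$ has a transverse homoclinic orbit $\Gamma$ with $\cN(\Gamma)\neq0$.
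\end{prop}

For the proof we enlarge the family of systems. Given $h>0$ and a diagonal matrix $K$, set $D:=\mathrm{Id}+hK$ and consider, for $X\in\re^{d}$,
\begin{equation}
X''=D\left(1-\frac{h}{2}-|X|^{2}\right)X,\qquad
X'\cdot D^{-1}X'+\left(\frac{h}{2}-1\right)|X|^{2}+\frac{|X|^{4}}{2}=h.
\label{buckled}
\end{equation}
For $h>2$ this is a rescaling of (\ref{sys}), with $D=\mathrm{diag}(\lambda_{k}^{2})$ and $H_{0}=h/(h/2-1)^{2}$. For $h<2$ the origin is unstable.

At a maximum of $|X|$ we write $X=\varrho q$ and $X'=hV/\sqrt{8}$, with $|q|=1$ and $V\perp q$. The radius $\varrho$ is determined by the energy, and $\varrho=\sqrt{2}+O(h^{2})$ as $h\to0$. Let $\cP_{h}:(q,V)\mapsto(\hat{q},\hat{V})$ be the passage to the next maximum, followed by the symmetry $X\mapsto-X$.

Let $\cQ_{\delta}$ be the symplectic map defined by $V=\nabla_{q}\cL$ and $\hat{V}=-\nabla_{\hat{q}}\cL$. Here the gradients are on the sphere, $y:=q\cdot\hat{q}>0$, and
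\begin{equation}
\cL(q,\hat{q}):=-\log y+\frac23\left(q\cdot Kq+\hat{q}\cdot K\hat{q}\right)+\delta\left(\frac{q\cdot K\hat{q}}{y}+\frac{1}{8y^{2}}\right).
\label{lagrangian}
\end{equation}
On compact sets this map is well defined and analytic for small $\delta$. We also set
$$w:=\frac{1}{y}+\delta\left(\frac{q\cdot K\hat{q}}{y^{2}}+\frac{1}{4y^{3}}\right).$$

\begin{lemma}[Passage near the equilibrium]\label{lem:passage}
Let $\delta:=\frac12h|\log h|$. As $h\to0^{+}$ we have $\cP_{h}=\cQ_{\delta}+O(h)$ on compact sets of $(q,V,K)$, and the same holds for all derivatives in these variables.
\end{lemma}

\begin{proof}
All estimates below are uniform in a complex neighborhood of the compact set, with $|X|^{2}$ read as $X\cdot X$ in the equations. By Cauchy's inequalities we can therefore ignore derivatives.

Let $f(t):=\sqrt{2}/\cosh t$ and $t_{h}:=\frac12|\log h|$. On $[0,t_{h}]$ we write $X=qf+h\xi_{1}+h^{2}\xi_{2}$, where
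$$\xi_{1}''-(1-f^{2})\xi_{1}+2f^{2}(q\cdot\xi_{1})q=f''Kq-\tfrac12fq,\qquad \xi_{1}(0)=0,\quad\xi_{1}'(0)=V/\sqrt{8}.$$
As $t\to+\infty$ we have $qf\sim\alpha e^{-t}$ with $\alpha:=\sqrt{8}\,q$, and $e^{-t}\xi_{1}$ has a limit $b$. The energy identity at order $h$ gives $\alpha\cdot b=-1/4$.

The part of $f\xi_{1}'-f'\xi_{1}$ orthogonal to $q$ has derivative $ff''(Kq)_{\perp}$, and $\int_{0}^{\infty}ff''=-2/3$. Hence $2\sqrt{8}\,b_{\perp}=V/2-\frac23(Kq)_{\perp}$, and so
$$b=-\frac{W_{0}}{4\sqrt{8}},\qquad W_{0}:=q-V+\tfrac43(Kq)_{\perp}.$$
Using $\alpha\cdot b=-1/4$ we find $\xi_{1}''-\xi_{1}=(K\alpha-8b)e^{-t}+O((1+t)e^{-3t})$. Therefore
$$\xi_{1}=be^{t}-\tfrac12(K\alpha-8b)te^{-t}+O(e^{-t}),$$
and this expansion can be differentiated.

The initial data of $\xi_{2}$ are bounded, and the linearized equation has a propagator of size $O(e^{t-s})$. A bootstrap therefore gives $|\xi_{2}|\leq C(1+t)e^{t}$ on $[0,t_{h}]$, together with
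$$\xi_{2}''-\xi_{2}=(Kb-|b|^{2}\alpha)e^{t}+O\left((1+t)e^{-t}+h(1+t)e^{t}+he^{3t}\right).$$
Integrating, at $t=t_{h}$ we obtain
$$\xi_{2}'+\xi_{2}=(Kb-|b|^{2}\alpha)te^{t}+O(e^{t}),\qquad \xi_{2}'-\xi_{2}=O(e^{t}).$$

Now set
$$U:=\frac{e^{t}(X-X')}{2\sqrt{8}},\qquad W:=-\frac{2\sqrt{8}}{h}e^{-t}(X+X'),\qquad
\cG:=U\cdot KW+\tfrac18|U|^{2}|W|^{2}.$$
Let $\Psi_{s}$ be the flow of $(-\partial_{W}\cG,\partial_{U}\cG)$. Since $ht_{h}=\delta$ and $\delta^{2}=O(h)$, the expansions above say that
$$(U,W)(t_{h})=\Psi_{\delta/2}(q,W_{0})+O(h).$$
During any further bounded time $X$ is $O(\sqrt{h})$, so $(U,W)$ changes by $O(h)$.

Apply the same result to $-X(t_{1}-t)$, where $t_{1}$ is the time of the next maximum. This solution has data $(\hat{q},-\hat{V})$, and its variables are $(sW,U/s)$ with $s=he^{t_{1}}/32$. This exchange preserves $\cG$ and reverses $\Psi$. Hence the two halves match when
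$$\Psi_{\delta}(q,W_{0})=\left(s\left(\hat{q}+\hat{V}+\tfrac43(K\hat{q})_{\perp}\right),\ \hat{q}/s\right)+O(h).$$
In the limit the energy level is $\{U\cdot W=1\}$, and the right-hand side parametrizes it diffeomorphically by $(\hat{q},\hat{V},s)$. So the implicit function theorem solves the matching condition.

The second component says that $W_{0}+\delta(KW_{0}+\frac14|W_{0}|^{2}q)$ is parallel to $\hat{q}$, up to $O(h)$. Since $q\cdot W_{0}=1$, we get
$$W_{0}=w\hat{q}-\frac{\delta}{y}K\hat{q}-\frac{\delta}{4y^{2}}q+O(h).$$
The part orthogonal to $q$ reads $V=\nabla_{q}\cL+O(h)$. The first component gives $\hat{V}=-\nabla_{\hat{q}}\cL+O(h)$ in the same way.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:homoclinic}]
We use (\ref{buckled}) with $d=2$, $K=\mathrm{diag}(0,\frac34k)$ and $q=(\cos\theta,\sin\theta)$, and we regard $V$ as a scalar. Thus $\mu^{2}=1+\frac34hk$.

By (\ref{meaning}), $a_{n}$ and $g_{n}$ are determined by the transfer matrices of a test mode and by their derivatives in the frequency. A change of linear coordinates for the test mode, smooth in the base point and in the frequency, and with determinant independent of the base point, alters them only by constant factors and telescoping terms. These do not affect $\cN$. In particular the rescaling does not affect it.

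\step{Signs}
On $P$ we have $(x')^{2}=(2-x^{2})(h+x^{2})/2$, and $\bar{a}=2\int(x')^{2}\,dt>0$. By (\ref{meaning}), $\bar{g}$ is the increment of $v/x$ between two turning points, where $v$ is the first component of $\zeta$. Since $(v/x)'=x^{-2}$, this is the finite part of $\int x^{-2}\,dt$. The finite part of $\int x^{-2}(2-x^{2})^{-1/2}\,dx$ is zero, and therefore
$$\bar{g}=\sqrt{2}\int_{-\sqrt{2}}^{\sqrt{2}}\frac{(h+x^{2})^{-1/2}-h^{-1/2}}{x^{2}\sqrt{2-x^{2}}}\,dx<0\qquad\forall h>0.$$

\step{An analytic family of homoclinic orbits}
Set $\cP_{0}:=\cQ_{0}$. With $\Delta_{n}:=\theta_{n+1}-\theta_{n}$, its orbits solve
$$\tan\Delta_{n}-\tan\Delta_{n-1}=k\sin2\theta_{n}.$$
This is an integrable discrete pendulum (compare \cite{BS}). If $\cosh\omega=1+k$, substitution shows that its separatrix from $\theta=0$ to $\theta=\pi$ is
\begin{equation}
\cot\theta_{n}=-\frac{\sinh(s+(n-\frac12)\omega)}{\cosh(\omega/2)},\qquad
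\tan\Delta_{n}=\frac{\sinh\omega}{\cosh(s+n\omega)},\qquad s\in\re.
\label{separatrix}
\end{equation}

For small $k$ and $h$ in any interval $[0,h_{1}]$, set $V=\sqrt{k}\,\tilde V$. In the variables $(\theta,\tilde V)$ we have
$$\cP_{h}=\mathrm{id}-\sqrt{k}\left(c_{1}(h)\tilde V,\ c_{2}(h)\sin2\theta\right)+O(k),$$
with $c_{1}$ and $c_{2}$ continuous and positive. For $h>0$ this follows from (\ref{slow}) and the signs above. Lemma~\ref{lem:passage} makes it uniform up to $h=0$, where $c_{1}=c_{2}=1$. Hence the origin is hyperbolic, and compact pieces of its unstable curve converge in $C^{1}$ to the pendulum separatrix as $k\to0$, uniformly in $h$ (see \cite{FS}).

In both regimes, the function $\theta+\hat{\theta}$ on the unstable curve reaches the value $\pi$ for the first time with nonzero derivative. This is an open condition. It therefore holds on a connected open set $\mathcal{U}\subseteq(0,+\infty)^{2}$ that contains $(h,k)$ whenever $k$ is small enough in terms of $h$, or $h$ is small enough in terms of $k$.

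In these regimes $\hat\theta$ is strictly monotone in $V$, so two consecutive angles determine the orbit. By reflection and time reversal, the orbit with $\theta_{0}+\theta_{1}=\pi$ satisfies $\theta_{1-n}=\pi-\theta_{n}$. It is thus a homoclinic orbit $\Gamma$ to $P$.

The invariant curves of a hyperbolic point depend analytically on parameters. Hence $\Gamma$, the angle between the two curves at $\Gamma$, and the exponentially convergent series $\cN(\Gamma)$ are real analytic on $\mathcal{U}$. It is enough to show that neither the angle nor $\cN$ vanishes identically, for then both are nonzero on a dense subset of $\mathcal{U}$.

Both quantities depend smoothly on the return map. For $\cN$ we mean the map with $d=3$ and $K=\mathrm{diag}(0,\frac34k,\varkappa)$, whose third component is the test mode. By Lemma~\ref{lem:passage}, for fixed $k$ they differ by $O(h)=o(\delta)$ from the same quantities for $\cQ_{\delta}$. We now show that, for large $k$, the latter have nonzero derivative at $\delta=0$.

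\step{The angle}
On (\ref{separatrix}) we have $2k\sin\theta_{n}\sin\theta_{n+1}=\cos\Delta_{n}\tan^{2}\Delta_{n}$. So the coefficient of $\delta$ in (\ref{lagrangian}) is $\frac18+\frac12\tan^{2}\Delta_{n}$, and the Melnikov potential is
$$\frac{\sinh^{2}\omega}{2}\sum_{n\in\mathbb{Z}}\frac{1}{\cosh^{2}(s+n\omega)}.$$
At a nondegenerate critical point of this potential the angle is a nonzero multiple of $\delta$, up to $O(\delta^{2})$ (see \cite{DR}). Our orbit corresponds to $s=0$. This point is critical by symmetry, and nondegenerate for large $k$ because the term $n=0$ dominates.

\step{The number $\cN$}
Let $y_{n}$ and $w_{n}$ refer to the pair $(q_{n},q_{n+1})$. The orbits of $\cQ_{\delta}$ satisfy
\begin{equation}
\left(w_{n}-\frac{\delta K}{y_{n}}\right)q_{n+1}+\left(w_{n-1}-\frac{\delta K}{y_{n-1}}\right)q_{n-1}-\frac83Kq_{n}=\nu_{n}q_{n}
\label{recurrence}
\end{equation}
for suitable real numbers $\nu_{n}$. A test mode $v_{n}$ solves the same equation with $\varkappa$ in place of $K$, and $\cos\theta_{n}$ is a solution for $\varkappa=0$.

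The $\varkappa$-derivative of the Wronskian $w_{n}(v_{n+1}\cos\theta_{n}-v_{n}\cos\theta_{n+1})$ gives $a_{n}$. The increments of $v_{n}/\cos\theta_{n}$, for unit Wronskian, give $g_{n}$. Up to constant factors and telescoping terms, we get
$$a_{n}=\cos^{2}\theta_{n}+\frac{3\delta}{4}\,\frac{\cos\theta_{n}\cos\theta_{n+1}}{y_{n}},\qquad
g_{n}=\frac{1}{w_{n}\cos\theta_{n}\cos\theta_{n+1}},$$
with $\bar{a}=1+3\delta/4$ and $\bar{g}=(1+\delta/4)^{-1}$.

Set $\delta=\tilde\delta/k^{2}$, $y_{0}=-\cos2\theta_{0}=Y/k$, and $\theta_{n}=\vartheta_{n}/k$ for $n\leq-1$. Take the component of (\ref{recurrence}) orthogonal to $q_{n}$ for $n\leq0$, and divide the one with $n=0$ by $k$. These equations are analytic in $(1/k,\tilde\delta,Y)$ and $(\vartheta_{n})\in\ell^{1}$. At $1/k=0$ they reduce to
$$\frac{1}{Y}+\frac{3\tilde\delta}{8Y^{2}}+\frac{\tilde\delta}{4Y^{3}}=1,\qquad 2\vartheta_{-1}=1,\qquad 2\vartheta_{n}=0\quad(n\leq-2).$$
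By the implicit function theorem the orbit is analytic in $(1/k,\tilde\delta)$ near $(0,0)$, and
$$Y=1+\tfrac58\tilde\delta+O(\tilde\delta^{2}+1/k),\qquad w_{0}=k+O(1).$$

Up to $O(k^{-2})$ we have $g_{0}=-2/k$ and $g_{\pm1}=1+1/(2k)$. Since $2\sin^{2}\theta_{0}=1+Y/k$, we obtain
$$\sum_{n}\left(\frac{a_{n}}{\bar{a}}-1\right)=-1-\frac{Y}{k}-\frac{3\tilde\delta}{8kY}+O(k^{-2}),\qquad
\sum_{n}\left(\frac{g_{n}}{\bar{g}}-1\right)=-1-\frac1k+O(k^{-2}).$$
The remainders are analytic, so $\partial\cN/\partial\tilde\delta=-1/k+O(k^{-2})$ at $\tilde\delta=0$. This is nonzero for large $k$.
\end{proof}

\subsection{Transfer to a nearby frequency}

By Lemma~\ref{lem:hill} and Proposition~\ref{prop:homoclinic} we can fix an arbitrarily small $H_{0}$, and $\mu\in(1,r_{+})$, such that $\Gamma$ exists and
\begin{equation}
\int_{\mu}^{r_{+}}\kappa(r)\frac{dr}{r}>\int_{r_{+}}^{+\infty}\kappa(r)\frac{dr}{r}.
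\label{dominate-mu}
\end{equation}

\begin{prop}[Complete transfer of energy]\label{prop:transfer}
Consider three modes with frequencies $1$, $\rho$, $\mu$, and let $P'$ be the simple mode with frequency $\rho$. If $\rho>1$ is close enough to~1, there is a periodic orbit $Q^{*}$ on which the first mode vanishes, such that $P\to Q^{*}$ in the three modes, and $Q^{*}\to P'\to Q^{*}$ in the last two.
\end{prop}

\begin{proof}
Let $\Lambda$ be a horseshoe that contains $P$ and $\Gamma$. The mode $z$ of frequency 1 does not vanish on $P\cup\Gamma$, so we may assume that it does not vanish on $\Lambda$.

Set $O_{1}:=P$. Let $O_{2}\subseteq\Lambda$ be a periodic orbit that follows $\Gamma$ once and then stays near $P$ for a long time. Along $O_{2}$ the integral of $g$ is negative, and the integral of $a/\bar{a}-g/\bar{g}$ is close to $\cN(\Gamma)\neq0$. Hence the positive numbers
$$k_{i}:=-\int_{O_{i}}a\,dt\Big/\int_{O_{i}}g\,dt,\qquad i=1,2,$$
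are different.

Put $\eta:=\rho-1$ and $\ell=\sqrt{\eta}\,\tilde\ell$ in (\ref{slow}). Averaging along $O_{i}$ and rescaling time gives $\theta'=-\tilde\ell$ and $\tilde\ell'=-k_{i}\sin\theta\cos\theta$. For $\Theta:=2\theta-\pi$ this is the pendulum
\begin{equation}
\Theta''+k(s)\sin\Theta=0,\qquad k(s)\in\{k_{1},k_{2}\}.
\label{pendulum}
\end{equation}
Its top $\Theta=-\pi$ corresponds to $z_{2}=0$, and its bottom $\Theta=0$ to $z_{1}=0$.

\step{The limit problem}
We construct a piecewise constant $k(s)$, equal to $k_{1}$ in the far past and periodic in the far future, for which top and bottom are hyperbolic and transversally connected.

In the far future we alternate $k_{1}$ and $k_{2}$, each for a quarter of its linear period. The multipliers at the bottom are then $-(k_{1}/k_{2})^{\pm1/2}$. So the bottom has a local stable curve, which is transverse to all small closed orbits of the $k_{1}$-pendulum.

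We leave the top along the $k_{1}$-separatrix. From a point close to the top on, we use the smaller of the two values while descending and the larger while ascending. Each swing multiplies the maximum of $1-\cos\Theta$ by a fixed factor less than~1. After finitely many swings we reach a small closed orbit of the $k_{1}$-pendulum.

We follow this orbit with $k=k_{1}$ until it meets the stable curve, adding many complete turns. The period is a function of the amplitude with positive derivative. Hence, as the number of turns grows, the tangent to the transported unstable curve converges to the tangent to the closed orbit. The intersection with the stable curve is then transverse.

\step{The true system}
Let $f$ be the return map of the two-mode system on cross sections of $\Lambda$, with coordinates $Z$. By (\ref{slow}), the return map of the three-mode system is
$$(Z,\theta,\tilde\ell)\mapsto\left(f(Z),\ \theta+\sqrt{\eta}\,g(Z)\tilde\ell,\ \tilde\ell-\sqrt{\eta}\,a(Z)\sin\theta\cos\theta\right)+O(\eta)$$
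in $C^{1}$, where $a(Z)$ and $g(Z)$ are integrals over one return. We cut off the perturbation for large $|\tilde\ell|$, regard $(\theta,\tilde\ell)$ as a point of a torus, and apply Theorem~\ref{thm:hyp}(3).

Choose an orbit of $\Lambda$ that is asymptotic to $P$ in the past and to a periodic orbit in the future. We require that it follows $O_{1}$ and $O_{2}$ for the times, of order $\eta^{-1/2}$, prescribed by $k(s)$. On the tori over this orbit, the induced maps of $(\theta,\tilde\ell)$ have the form above with an error $o(\sqrt{\eta})$ in $C^{1}$. Their compositions over $O(\eta^{-1/2})$ returns thus converge in $C^{1}$ to the evolution of (\ref{pendulum}).

Top and bottom are exactly invariant, and the local unstable and stable curves converge in $C^{1}$. So the transverse intersection persists for small $\eta$. It gives an orbit from $P$ to a periodic orbit $Q^{*}\subseteq\{z_{1}=0\}$.

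The directions normal to the tori are hyperbolic, so a bounded solution of the linearized map is tangent to the tori. Hence hyperbolicity and transversality hold in the full system. Finally, $Q^{*}$ and $P'$ belong to the continuation of $\Lambda$ to the frequencies $(\rho,\mu)$, and therefore $Q^{*}\to P'\to Q^{*}$.
\end{proof}

\subsection{The infinite chain}

Given frequencies $\lambda_{n}$, $n\in\mathbb{Z}$, let $P_{n}$ be the $n$-th simple mode.

\begin{prop}[Heteroclinic chain]\label{prop:chain}
There are integers $2\leq I<J$ and numbers $\rho_{-}>1$, $\gamma_{0}>0$, $B>0$ with the following property. For every integer $L\geq2$ there is a periodic sequence of numbers $\rho_{n}\in(\rho_{-},2)$ such that, whenever the ratios $\lambda_{n+1}/\lambda_{n}$ are uniformly close enough to $\rho_{n}$, there are periodic orbits $Q_{n}$ in the modes $\{n,n+I-1\}$ as follows.
\begin{enumerate}
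\item \emph{(Connections).} We have $P_{n}\to Q_{n+1}$ in $\{n,\ldots,n+J\}$, along an orbit that involves only the modes $n$, $n+1$, $n+I$. We have $Q_{n}\to P_{n}$ in $\{n,\ldots,n+J-1\}$, along an orbit that involves only the modes $n$, $n+I-1$.
\item \emph{(Lower modes).} Along $Q_{n}$, the monodromy of the mode $n-1$ has $|\mathrm{tr}|>3$, and the modes $n-j$ with $2\leq j\leq L$ are elliptic. Moreover, $\lambda_{n}\int_{Q_{n}}|z_{n+I-1}|^{2}\,dt\leq B$.
\item \emph{(Higher modes).} For every $k$,
$$\sum_{j=I}^{J-1}\kappa\left(\frac{\lambda_{k}}{\lambda_{k-j}}\right)\geq\gamma_{0}+\sum_{j\geq J}\kappa\left(\frac{\lambda_{k}}{\lambda_{k-j}}\right).$$
\end{enumerate}
After rescaling time by $\lambda_{n}$, these orbits vary in finitely many compact families on which (1) and (2) hold.
\end{prop}

\begin{proof}
Let $\rho:=\mu^{1/I}$, and let $J$ be the largest integer with $\rho^{J}<r_{+}$. For $\lambda_{n}=\rho^{n}$, the two sums in (3), multiplied by $\log\rho$, are Riemann sums for (\ref{dominate-mu}). Fix $I$ so large that (3) holds strictly for some $\gamma_{0}>0$ and Proposition~\ref{prop:transfer} applies. Fix $\rho_{-}\in(1,\rho)$.

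For all ratios close to $\rho$, statement (3) remains true. We also have orbits $Q_{n}^{*}$ with $P_{n-1}\to Q_{n}^{*}$ in $\{n-1,n,n+I-1\}$, and $Q_{n}^{*}\to P_{n}\to Q_{n}^{*}$ in $\{n,n+I-1\}$.

\step{Scattering along a homoclinic orbit}
Take a transverse homoclinic orbit to $P_{n}$, and a lower mode $n-j$ as a test mode. In a suitable complex coordinate its monodromy $R$ along $P_{n}$ is the multiplication by $e^{i\alpha_{j}}$.

Let $\Phi_{N}$ be its transfer matrix from $N$ turns before to $N$ turns after a fixed central piece of the homoclinic orbit. The tails converge exponentially, so $R^{-N}\Phi_{N}R^{-N}$ has a limit $Y\mapsto\mathsf{a}_{j}Y+\mathsf{b}_{j}\overline{Y}$, with $|\mathsf{a}_{j}|^{2}-|\mathsf{b}_{j}|^{2}=1$. By Theorem~\ref{thm:hyp}(2), this segment is exponentially close to a periodic orbit. Along that orbit the trace of the monodromy is
\begin{equation}
2\,\mathrm{Re}\left(\mathsf{a}_{j}e^{2iN\alpha_{j}}\right)+o(1)\qquad\text{as }N\to+\infty.
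\label{trace}
\end{equation}

Let $\Gamma_{n}$ be a homoclinic orbit that follows $P_{n}\to Q_{n}^{*}\to P_{n}$ with $l$ turns near $Q_{n}^{*}$. The mode $n-1$ is hyperbolic along $Q_{n}^{*}$, so $|\mathsf{a}_{1}|\to+\infty$ as $l\to+\infty$. We fix $l$ so that $|\mathsf{a}_{1}|>2$. We then fix $B$ larger than $1+\lambda_{n}\int_{\Gamma_{n}}|z_{n+I-1}|^{2}\,dt$ for all ratios close to $\rho$. Nothing so far depends on $L$.

\step{Choice of the frequencies}
Fix $p>L+J+1$, and consider sequences with $\lambda_{n+p}=\rho^{p}\lambda_{n}$ and ratios close to $\rho$. The frequencies $\lambda_{n-L},\ldots,\lambda_{n+J}$ can be varied independently. By Lemma~\ref{lem:add}, the transversality of one of our connections with respect to a further hyperbolic mode in this range is an open and dense condition.

By Lemma~\ref{lem:hill} and Baire's theorem, we can therefore arrange two things for every $n$. First, $\Gamma_{n}$ is transverse in $\{n,\ldots,n+J-1\}$. Second, $\pi,\alpha_{1},\ldots,\alpha_{L}$ are rationally independent.

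By Kronecker's theorem there are arbitrarily large $N$ for which (\ref{trace}) has modulus larger than 3 for $j=1$, and smaller than 1 for $2\leq j\leq L$. Let $Q_{n}$ be the corresponding periodic orbit. For large $N$ it satisfies (2). By Theorem~\ref{thm:hyp}(2), it also satisfies $P_{n}\to Q_{n}\to P_{n}$ in $\{n,\ldots,n+J-1\}$, along orbits in the modes $n$, $n+I-1$. All these properties are open.

By transitivity, $Q_{n}^{*}\to Q_{n}$ in $\{n,n+I-1\}$. The mode $n-1$ is hyperbolic at both ends, so we can add it after a small change of frequencies. Transitivity then gives $P_{n-1}\to Q_{n}$ in three modes. The remaining modes up to $n+J-1$ are hyperbolic at both ends, so we can add them after one more small change. This proves (1).

Only finitely many open conditions are involved, which gives the last claim.
\end{proof}

\section{The cascade}\label{sec:cascade}

Let $H_{0}$ be as above, and let $x_{*}>0$ be defined by $M(x_{*}^{2})=H_{0}$.

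\begin{prop}[Blow-up along the chain]\label{prop:cascade}
Assume (Hp-K) and (Hp-S). There are constants $\Lambda_{0}$ and $C_{0}$ with the following property. Let $\lambda_{0}\geq1$ belong to the spectrum of $A^{1/2}$, and assume that either $\lambda_{0}\geq\Lambda_{0}$ or this spectrum contains $[\lambda_{0},+\infty)$. Let $\psi\geq0$ be a nondecreasing function that satisfies (\ref{nqa}).

Then there are numbers $\lambda_{k}\in[\lambda_{0},2^{k}\lambda_{0}]$, unit vectors $e_{k}$ with disjoint spectral supports in $[\lambda_{k}/2,2\lambda_{k}]$, and a datum of energy $H_{0}$ of the form
\begin{equation}
A^{1/2}u_{0}=x_{*}e_{0}+\sum_{k\geq0}\xi_{k}e_{k},\qquad u_{1}=\sum_{k\geq0}\pi_{k}e_{k},\qquad
|(\xi_{k},\pi_{k})|\leq\frac{e^{-\psi(2\lambda_{k})}}{4^{k+1}},
\label{data}
\end{equation}
such that
\begin{equation}
\LS(u_{0},u_{1})\leq C_{0}\left(\frac{1}{\lambda_{0}}+\int_{\lambda_{0}}^{+\infty}\frac{\psi(\sigma)}{\sigma^{2}}\,d\sigma\right).
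\label{time}
\end{equation}
If $\lambda_{0}^{2}$ is an eigenvalue of $A$, then $e_{0}$ can be any corresponding unit eigenvector.
\end{prop}

\begin{proof}
We choose $\lambda_{1},\lambda_{2},\ldots$ in the spectrum of $A^{1/2}$, with ratios as in Proposition~\ref{prop:chain}. Until the last step we assume that all $\lambda_{k}$ are eigenvalues, so that (\ref{sys}) applies.

The parameters are chosen in this order: $L$, the chain, a large integer $L'$, a small $\delta>0$, and large constants $D_{1},D_{2},D_{3}$. None of them depends on $\psi$ or $\lambda_{0}$. We write $o(1)$ for quantities that tend to 0 with $\delta$. Constants $C$ do not depend on $\delta$, constants $C_{\delta}$ may, and neither depend on the $D_{i}$.

Let $N$ be $\lambda_{0}$ times the bracket in (\ref{time}), and set
$$\tau_{n}:=\left\lceil D_{3}\left(\psi(2\lambda_{n+J})+n+N\right)\right\rceil,\quad
T:=\lambda_{0}\sum_{n\geq0}\frac{\tau_{n}}{\lambda_{n}},\quad
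\tau_{n}':=\left\lceil D_{1}(n+\log(2+T))\right\rceil.$$
Since $\psi$ is monotone and the ratios lie in $[\rho_{-},2]$, we have $T\leq CD_{3}N$. Hence $\tau_{n}\geq D_{2}\tau_{n}'$ for all $n$ if $D_{3}$ is large. From now on we rescale time so that $\lambda_{0}=1$.

\step{The reference orbit}
In each connection we fix a compact piece, called a \emph{transition}, outside which the orbit is $\delta^{2}$-close to its limit orbits. The reference orbit starts with $\tau_{0}$ turns on $P_{0}$. Its \emph{stage} $n$ consists of four parts:
\begin{itemize}
\item a \emph{wait} of $\tau_{n}$ turns near $P_{n}$;
\item the transition from $P_{n}$ to $Q_{n+1}$;
\item a wait of $\tau_{n}'$ turns near $Q_{n+1}$;
\item the transition from $Q_{n+1}$ to $P_{n+1}$.
\end{itemize}
During a wait we follow the incoming connection. At its end we jump, by $O(\delta^{2})$, to the outgoing one. If $D_{2}$ is large, stage $n$ lasts at most $C\tau_{n}/\lambda_{n}$.

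The modes $0,\ldots,J-1$ are \emph{active} at time 0. The mode $k\geq J$ becomes active at the end of the wait near $P_{k-J}$. The mode $k$ becomes inactive at the end of the wait near $Q_{k+1}$. Along each connection, the active modes are then exactly those listed in Proposition~\ref{prop:chain}(1).

We choose cross sections along the reference orbit, one per turn near the periodic orbits and a bounded number of others per connection. Near $P_{n}$ and $Q_{n}$ we use a piece of $\{p_{n}=0,\ x_{n}>0\}$, and we eliminate $x_{n}$ by means of the energy.

\step{A boundary value problem}
Fix $n_{*}$, keep only the modes $k<n_{*}+J$, and stop at the end of the wait near $P_{n_{*}}$. For $\chi\in[0,1]$ set
$$b:=\chi\sum_{\rm inactive}x_{k}^{2},\qquad E:=H_{0}-\chi\sum_{\rm inactive}p_{k}^{2}.$$
Let all modes solve $z_{k}'=\lambda_{k}\sA(c)z_{k}$, with
\begin{equation}
c=1+b+\sum_{\rm active}x_{k}^{2},\qquad \sum_{\rm active}p_{k}^{2}+M(c-1)=E.
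\label{homotopy}
\end{equation}
The second identity is preserved by the flow. When a mode $k$ changes status, on the appropriate section, we restore this identity by adjusting the eliminated variable by $O(|z_{k}|^{2})$. For $\chi=1$ no adjustment occurs, and we have system (\ref{sys}).

We impose the following conditions. Stable and unstable components refer to the monodromy along the nearby periodic orbit.
\begin{itemize}
\item Each mode $k\geq1$ has zero stable component at the first time it is active.
\item Each mode $k\neq n_{*}$ has zero unstable component at the last time it is active.
\end{itemize}
These are $2(n_{*}+J-1)$ equations in as many initial data.

Let $\delta_{1}:=\delta(1+T)^{-1/2}$. We consider the equations on the open set $\Omega$ of initial data and parameters $\chi$ for which
\begin{equation}
\sup_{i}|d_{i}|<\delta,\qquad\quad |z_{k}(t)|<\delta_{1}\lambda_{k}^{-2}\quad\text{while $k$ is inactive}.
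\label{bootstrap}
\end{equation}
Here $d_{i}$ is the deviation of the active modes from the reference orbit on the $i$-th section, and the second bound includes the switching times.

In $\Omega$, the pair $\beta:=(b,E)$ is within $C\delta^{2}$ of $(0,H_{0})$, and its total variation is at most $C\delta_{1}^{2}(1+T)\leq C$. During stage $n$ we have
\begin{equation}
|c'|\leq C\lambda_{n},\qquad |c''|\leq C\lambda_{n}^{2}.
\label{c2}
\end{equation}
The jumps of $c$ and $c'/\lambda_{n}$ at the switching times have a bounded sum.

In the next three steps we show that every solution in $\Omega$ satisfies (\ref{bootstrap}) with both bounds halved.

\step{Active modes}
The deviations $d_{i}$ solve the linearized equations along the reference orbit with errors $O(\delta^{2})$. These errors come from the quadratic terms, the jumps, and $\beta$.

Along each connection there is an exponential dichotomy. At the end of a wait, the incoming and outgoing projections are $o(1)$-close to those of the periodic orbit, for which the entering or leaving mode decouples. We solve for the stable components forward in time, and for the unstable ones backward. Our boundary conditions provide exactly the data needed when a mode enters or leaves, and the $o(1)$ mismatches are absorbed by a Neumann series.

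Thus the linear problem has an inverse that is bounded in $\ell^{\infty}$, uniformly in $n_{*}$, in $\delta$, and in the waits. We conclude that $\sup|d_{i}|\leq C\delta^{2}\leq\delta/2$.

Each mode solves exactly the test equation with the coefficient $c$. Between consecutive sections, $c$ is $o(1)$-close to its reference value. So, for frequencies in a fixed range relative to $\lambda_{n}$, the rates of growth and decay per turn differ from the reference ones by $o(1)$.

\step{A mode before its use}
Let $k\geq J$. The mode $k$ vanishes on the reference orbit until the end of the wait near $P_{k-I}$. From its activation to that time its test equation has a dichotomy, by Proposition~\ref{prop:chain}(1). The mode starts in the unstable cone and ends with size at most~1. Hence its size at activation is at most
$$C_{\delta}\exp\left(-\sum_{j=I}^{J-1}\left(\kappa(\lambda_{k}/\lambda_{k-j})-o(1)\right)\tau_{k-j}\right).$$

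We now go backward through the stages $n=k-j$ with $j\geq J$. For $j\leq L'$, the logarithm of $|z_{k}|$ grows by at most
$$\left(\kappa(\lambda_{k}/\lambda_{n})+o(1)\right)\tau_{n}+C_{\delta}\tau_{n}'.$$
For $j>L'$ we use the variable $Y$ of (\ref{liouville}), with $r=\lambda_{k}$, and the identity
$$\left(|Y|^{2}+\frac{c'}{4\lambda_{k}c^{3/2}}\,\mathrm{Im}\,Y^{2}\right)'=\left(\frac{c'}{4\lambda_{k}c^{3/2}}\right)'\mathrm{Im}\,Y^{2}.$$
By (\ref{c2}), these stages together contribute at most $C+C\sum_{j>L'}\rho_{-}^{-j}\tau_{k-j}$, with $C$ independent of $L'$.

Since $\tau_{n}$ is nondecreasing, we can apply Proposition~\ref{prop:chain}(3). If $L'$ is large, $\delta$ is small and $D_{2}$ is large, we obtain
\begin{equation}
|z_{k}(t)|\leq C_{\delta}\exp\left(-\tfrac12\gamma_{0}\tau_{k-J}\right)\qquad\text{before activation}.
\label{before}
\end{equation}
For large $D_{1}$ this is at most $\frac12\delta_{1}\lambda_{k}^{-2}$.

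The modes $1\leq k<J$ start in the unstable cone of $P_{0}$. So $|z_{k}(0)|\leq C_{\delta}e^{-\gamma_{1}\tau_{0}}$ for some fixed $\gamma_{1}>0$.

\step{A mode after its use}
Along $Q_{k+1}$ the mode $k$ has $|\mathrm{tr}|>3$, and hence an exponent larger than $0.9$ per turn. Its unstable component vanishes at the end of the wait. So when it becomes inactive its size is at most $C_{\delta}\exp(-\frac34\tau_{k}')$.

To control it afterwards we construct an adapted energy. Let $P_{\beta}$ be the periodic orbit $p^{2}+M(b+x^{2})=E$ of $z'=\sA(1+b+x^{2})z$. For $z\in P_{\beta}$, let $\Phi$ be the monodromy, based at $z$, for the frequency $r\leq1/\rho_{-}$. The quadratic form
$$\cE(\zeta):=r^{-1}(\Phi\zeta)\wedge\zeta$$
is conserved by test modes along $P_{\beta}$. It is smooth in $(r,\beta,z)$ up to $r=0$. At $r=0$ it equals $\cE_{0}(\zeta)=\int_{P_{\beta}}(\sA(c)\zeta)\wedge\zeta\,dt$, which is positive definite and depends only on $\beta$. By Lemma~\ref{lem:hill}, $\cE$ is positive definite for all $r\in[0,1/\rho_{-}]$.

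Write $\cE=\cE_{0}+r\cE_{1}$, and extend $\cE_{1}$ smoothly to all $z\in\re^{2}$, with compact support. Then $\cE$ is uniformly positive definite when $z$ is near $P_{\beta}$, and for all $z$ when $r$ is small.

During a wait near $P_{n}$ or $Q_{n}$ with $n>k$, we evaluate $\cE$ at $r=\lambda_{k}/\lambda_{n}$, $z=z_{n}$, $\zeta=z_{k}$. Let $\Sigma$ be the sum of $|z_{j}|^{2}$ over the active modes $j\neq n$. By (\ref{homotopy}), both $c-1-b-x_{n}^{2}$ and the distance of $z_{n}$ from $P_{\beta}$ are $O(\Sigma)$. Since $\partial_{z}\cE=O(r)$, we obtain
\begin{equation}
|\cE'|\leq C_{1}\left(|\beta'|+\lambda_{k}\Sigma\right)|z_{k}|^{2},
\label{adiabatic}
\end{equation}
where $C_{1}$ depends only on $H_{0}$ and $\rho_{-}$.

The variation of $\beta$ contributes a bounded amount to the growth of $\log|z_{k}|$. The other contributions are as follows.
\begin{itemize}
\item Near $P_{n}$ the other active modes are hyperbolic and bounded, so $\lambda_{n}\int\Sigma\,dt\leq C$ over the whole wait. By (\ref{adiabatic}), this wait contributes at most $Cr$.
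\item In a transition we use $\cE_{0}$. The transition and the two changes of energy contribute at most $C_{\delta}r$.
\item Near $Q_{k+j}$ with $2\leq j\leq L$ the mode $k$ is elliptic. This wait contributes at most $C_{\delta}+o(1)\tau_{k+j}'$.
\item Near $Q_{k+j}$ with $j>L$ we have $\lambda_{k+j}\int\Sigma\,dt\leq B+1$ on each turn. If $L$ is large, $\cE$ is positive definite there. This wait contributes at most $C_{2}(B+1)\rho_{-}^{-j}\tau_{k+j}'$, where $C_{2}$ depends only on $H_{0}$ and $\rho_{-}$.
\end{itemize}

We have $\tau_{k+j}'\leq(1+2j)\tau_{k}'$. Since $C_{2}$, $B$ and $\rho_{-}$ do not depend on $L$, we can choose $L$ at the outset so that
$$C_{2}(B+1)\sum_{j>L}(1+2j)\rho_{-}^{-j}\leq\frac14.$$
For small $\delta$ the total growth is then at most $C_{\delta}+\frac12\tau_{k}'$. Hence, if $D_{1}$ is large,
$$|z_{k}(t)|\leq C_{\delta}\exp\left(-\tfrac14\tau_{k}'\right)\leq\tfrac12\delta_{1}\lambda_{k}^{-2}\qquad\text{after deactivation}.$$

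\step{Existence}
By the last three steps, the solutions of the boundary value problem form a compact subset of $\Omega$.

For $\chi=0$ the inactive modes do not act on the active ones. The bounded inverse found above and the contraction principle give exactly one solution for the active modes with $\sup|d_{i}|<\delta$, and it is nondegenerate. The inactive modes are then determined by linear Cauchy problems. They satisfy (\ref{bootstrap}) by the last two steps, which for $\chi=0$ do not use the second bound in (\ref{bootstrap}).

So the Brouwer degree is $\pm1$ for $\chi=0$, and by homotopy invariance there is a solution for $\chi=1$. Its initial data satisfy (\ref{data}) if $D_{3}$ is large. For $k\geq1$ this follows from (\ref{before}) and the bound after it. For $k=0$ it follows from $p_{0}(0)=0$ and the energy identity.

Now let $n_{*}\to+\infty$. Along a subsequence the initial data converge, and the time at which the wait near $P_{n}$ ends converges to some $t_{n}\leq CT$. By (\ref{bootstrap}), the solutions converge in $D(A^{3/4})\times D(A^{1/4})$ on each $[0,t_{n}]$. The limit is thus the solution of Theorem~\ref{thm:local}. It satisfies $|z_{n}(t_{n})|^{2}\geq x_{*}^{2}/2$, and therefore
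$$|A^{1/4}u'(t_{n})|^{2}+|A^{3/4}u(t_{n})|^{2}\geq\lambda_{n}x_{*}^{2}/2\to+\infty.$$
Undoing the rescaling of time, we obtain (\ref{time}).

\step{General spectrum}
Choose unit vectors $e_{k}$ whose spectral measures $\varpi_{k}$ are supported within distance $\ep_{k}$ of $\lambda_{k}$. Let $z_{k}(t,\nu)$ be the test mode of frequency $\nu$ with initial value $z_{k}(0)$. We add to $b$ the term
$$\chi\sum_{k}\int\left(x_{k}(t,\nu)^{2}-x_{k}(t)^{2}\right)d\varpi_{k}(\nu),$$
and we subtract from $E$ the analogous term with $p_{k}$. The energy identity in (\ref{homotopy}) is still preserved. For $\chi=0$ nothing changes, and for $\chi=1$ we obtain (\ref{K}).

By Gronwall's lemma, $|z_{k}(t,\nu)-z_{k}(t)|\leq\ep_{k}\exp(C\lambda_{k}T)$ on the support of $\varpi_{k}$. We choose $\ep_{k}$, independently of $n_{*}$, so that this is at most $\delta_{1}^{2}\lambda_{k}^{-4}$ and the supports are as required. The new terms and their first two derivatives then obey the same bounds as the contributions of inactive modes, and the proof goes through unchanged.
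\end{proof}

\section{Proof of the main results}\label{sec:proofs}

Let $S$ be a set of indices, and let $v_{S}$ be the part of the datum given by the terms with $k\in S$ of the two series in (\ref{data}). Since $1+2\lambda_{k}\leq3\cdot2^{k}\lambda_{0}$, we have
\begin{equation}
\|v_{S}\|_{\varphi}^{2}\leq\lambda_{0}\sup_{k\in S}e^{\varphi(2\lambda_{k})-2\psi(2\lambda_{k})},\qquad
\|v_{S}\|_{0}^{2}\leq\lambda_{0}\sup_{k\in S}e^{-2\psi(2\lambda_{k})}.
\label{norms}
\end{equation}

\subsection{Proof of Theorem~\ref{thm:blowup}}

For statement (1), we take $H_{0}\leq\ep$ and apply Proposition~\ref{prop:cascade} with $\psi=\varphi$. The norm is finite by (\ref{norms}). The right-hand side of (\ref{time}) tends to 0 as $\lambda_{0}\to+\infty$.

For statement (2), we first fix $\lambda_{0}\geq2$ such that $[\lambda_{0},+\infty)$ is contained in the spectrum of $A^{1/2}$. The term $x_{*}e_{0}$ has squared norm at most $(1+2\lambda_{0})e^{\varphi(2\lambda_{0})}H_{0}$, which is small if $H_{0}$ is small. We then take $\psi$ equal to $\varphi$ plus a large constant, and use (\ref{norms}). Finally, $|u_{0}|\leq|A^{1/2}u_{0}|$ because all frequencies involved are at least~1.
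\qed

\subsection{Proof of Theorem~\ref{thm:span}}

\step{Lower bound}
We adapt the frequency splitting used for quasi-analytic data in \cite{Nishihara,GG-qa}, and apply it directly to the perturbed solution $u$. Let $c:=m(|A^{1/2}u|^{2})$, let $G(t):=\int_{0}^{t}|c'|/c$, and let $\varpi_{t}$ be the spectral measure associated with $(u(t),u'(t))$.

By conservation of energy, the mass of $\varpi_{t}$ is bounded, and so are $c$ and $m'(|A^{1/2}u|^{2})$. At each frequency we have $(p^{2}+cx^{2})'=c'x^{2}$, and therefore $\varpi_{t}\leq Ce^{G(t)}\varpi_{0}$. Hence, for every $N\geq1$,
$$G'\leq C\int\lambda\,d\varpi_{t}\leq CN+Ce^{G}\left(R^{2}e^{-\varphi(N)}+\ep^{2}\right).$$
We choose $N=\max\{1,\varphi^{-1}(G)\}$. As long as $G\leq|\log\ep|$, this gives $G'\leq C\max\{1,\varphi^{-1}(G)\}$.

If the life span is finite, then $G$ is unbounded by Theorem~\ref{thm:local}. The life span is therefore at least
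$$\frac1C\int_{0}^{|\log\ep|}\frac{ds}{\max\{1,\varphi^{-1}(s)\}}=\frac{\cT_{\varphi}(\ep)}{C},$$
where the equality follows from Fubini's theorem.

\step{Upper bound}
We fix $H_{0}$ and $\lambda_{0}$, and apply Proposition~\ref{prop:cascade} with
$$\psi:=\min\{\varphi,|\log\ep|\}+\log\lambda_{0}.$$
Let $S:=\{k:\varphi(2\lambda_{k})\geq|\log\ep|\}$. By (\ref{norms}) we have $\|v_{S}\|_{0}\leq\ep$, and the rest of the datum is bounded in $\|\cdot\|_{\varphi}$ independently of $\ep$.

By (\ref{time}), the life span is at most $C(1+\cT_{\varphi}(\ep))$. This proves the claim, because $\cT_{\varphi}(\ep)\geq\min\{\varphi(1),\log2\}>0$.

\step{Simple modes}
We take for $e_{0}$ an eigenvector, and for $\psi$ the constant $|\log\ep|+\log\lambda_{0}$. By (\ref{norms}), the datum is within distance $\ep$ of $(x_{*}e_{0}/\lambda_{0},0)$. By (\ref{time}), its life span is at most $C|\log\ep|$.
\qed

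\end{document}
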